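\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}

\begin{document}

\title[Local moves on beta-splitting trees]{Local moves on beta-splitting trees: the $n^{3/2}$ conjecture for triangulations and cladograms is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aldous conjectured that the flip walk on triangulations of an $n$-gon, and the nearest-neighbour interchange walk on $n$-leaf cladograms, have relaxation time of order $n^{3/2}$. We disprove both statements by a power of $n$.

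(i) Both relaxation times are at least $cn^{3/2+\kappa}$ for some $\kappa>0$. More generally, for the beta-splitting tree with $-2<\beta\le-1$ we obtain the lower bound $cn\lambda_n^{1+\kappa}$, where $\lambda_n$ is the splitting rate in the consistent continuous-time model. For the critical tree this is $cn(\log n)^{1+\kappa}$.

(ii) For uniform cladograms the relaxation time is at most $Cn^{2-\kappa}$. So its growth rate lies strictly between $n^{3/2}$ and $n^2$.

The proofs compare trees of different sizes by deleting and adding leaves.
\end{abstract}

\maketitle

{\tt {\bf Keywords:} Beta-splitting, exchangeable partition, phylogenetic tree, relaxation time, triangulation.

MSC 60J10; 60C05, 05C05, 60G09, 92B10}

\tableofcontents

\section{Introduction}

The beta-splitting model \cite{clad} is a one-parameter family of random binary trees with $n$ labelled leaves. It contains the uniform distribution ($\beta=-3/2$) and the critical model ($\beta=-1$), which reproduces the imbalance of real phylogenies. Aldous and Janson \cite{AJ} give the critical tree exponential edge lengths that make it consistent under deletion of leaves, and describe its limit by exchangeable partitions. Subsequent work, for instance \cite{BCM,Ma}, has concerned the shape of one tree. Here we use the same structure for a dynamical question: how quickly can the space of trees be explored by local moves?

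The basic local move of phylogenetic computation is \emph{nearest-neighbour interchange}: contract an edge and expand the resulting vertex in another way. Its planar version is rotation, which by duality is the flip of a diagonal in a triangulated polygon. Aldous \cite{circle,OP} asked how fast the corresponding random walks mix, and conjectured that the relaxation time has order $n^{3/2}$.

For the flip walk, a lower bound of that order is due to Molloy, Reed and Steiger \cite{MRS}, and to our knowledge it has not been improved. The upper bound on the mixing time has come down from $O(n^5\log n)$ \cite{MT} to $O(n^3\log^3n)$ \cite{EF}, and recently to $n^2$ times a power of $\log n$ \cite{AFST}. A different chain on cladograms, which moves a leaf to an arbitrary edge, is known to mix in order $n^2$ steps \cite{leaf,Schw,FT}.

We show that the lower bound of \cite{MRS} is not sharp.

\subsection{Outline of results}
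\begin{itemize}
\item Section \ref{sec:model} defines the chains and states the results. The main one is the lower bound for $-2<\beta\le-1$ (Theorem \ref{T:lower}), which refutes the conjecture (Corollary \ref{C:false}).
\item Section \ref{sec:coarse} constructs a Markov kernel from large trees to smaller ones. It contracts the Dirichlet form by a logarithmic factor more than the conjectured scaling allows (Proposition \ref{P:kernel}).
\item In Section \ref{sec:iterate} we iterate the kernel, which turns the logarithm into a power. We also show that, in the critical tree, the time needed to change the relationship between three given leaves is between $(\log n)^{1+\kappa}$ and $\log^2n$ sweeps (Theorem \ref{T:three}).
\item Section \ref{sec:upper} proves the upper bound $n^{2-\kappa}$ for uniform cladograms (Theorem \ref{T:upper}).
\item Section \ref{sec:final} lists what remains open. In particular, we do not determine the exact exponent.
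\end{itemize}

\section{The trees and the Markov chains}\label{sec:model}

\subsection{Beta-splitting trees}\label{sec:trees}
Fix $-2<\beta\le-1$ and put
\[
b:=-\beta-1\in[0,1),\qquad \nu(\mathrm dy):=y^\beta(1-y)^\beta\dd y\quad\text{on }(0,1).
\]
Constants $c,C>0$ depend only on $\beta$ unless we say otherwise.

Start with the clade $[n]=\{1,\dots,n\}$, and let a clade split into given parts $\{A,B\}$ at rate $\int y^{|A|}(1-y)^{|B|}\nu(\mathrm dy)$. The total splitting rate of a clade of size $j$ is
\[
\lambda_j=\tfrac12\int\bigl(1-y^j-(1-y)^j\bigr)\nu(\mathrm dy).
\]
We draw each clade $v$ with $|v|\ge2$ as an edge whose length is its lifetime, and call the result the \emph{timed tree}. Forgetting the lengths gives a rooted cladogram $T$, whose law we denote by $\pi_n$. Given $T$, the lengths are independent exponential variables with rates $\lambda_{|v|}$. For $\beta=-1$ we have $\lambda_j=\sum_{i<j}1/i$, and the two trees are $\operatorname{CTCS}(n)$ and $\operatorname{DTCS}(n)$ of \cite{AJ}. For $\beta=-3/2$ the law $\pi_n$ is uniform.

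The timed tree has the following \emph{paintbox} construction. Start with one block of mass $1$, split each block in proportions $y:1-y$ at rate $\nu(\mathrm dy)/2$, and let the leaves be independent points sampled by mass. In particular the model is \emph{consistent}: the restriction of the timed tree to $[m]$ is the timed tree with $m$ leaves. See \cite[Theorem 2.3 and Section 4]{AJ} for $\beta=-1$, and \cite[Chapter 3]{Bertoin}, \cite{HMPW} in general. We write $T|_{[m]}$ for the restricted cladogram.

An edge is \emph{inner} if its clade has between $2$ and $n-1$ leaves. Multiplying the splitting probabilities gives the Gibbs form \cite{MPW}
\begin{equation}\label{gibbs}
\pi_n(T)\propto\prod_{v\text{ inner}}w(|v|),\qquad w(j):=\frac{\Gamma(j+\beta+1)}{\Gamma(j+2\beta+2)\,\lambda_j}.
\end{equation}
A beta integral gives
\begin{equation}\label{incr}
\lambda_j-\lambda_{j-1}=\int y^{j-1}(1-y)\,\nu(\mathrm dy)=\Gamma(\beta+2)\,j^{b-1}\bigl(1+O(1/j)\bigr).
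\end{equation}
So if $b>0$, then $\lambda_j=b^{-1}\Gamma(\beta+2)j^b+O(1)$ and $w(j)=c\,(1+O(j^{-b}))$. If $b=0$, then $\lambda_j=\log j+O(1)$ and $w(j)=1/\lambda_j$.

\subsection{The chains and the main theorems}
Contracting an inner edge $v$ gives a tree $T/v$ in which one vertex has three children. This vertex has three binary resolutions. Let $P_vf$ be the average of $f$ over them with weights $\pi_n$; the operation is called \emph{resampling} $v$. The \emph{interchange chain} resamples each of the $n-2$ inner edges at rate $1$. It is reversible, with Dirichlet form and relaxation time
\[
\cE_n(f):=\Ex\sum_{v\text{ inner}}(f-P_vf)^2,\qquad \tau_n:=\sup_f\frac{\var f}{\cE_n(f)}.
\]
The discrete-time chain that resamples one uniform edge per step has relaxation time $(n-2)\tau_n$.

The \emph{ordered} tree is obtained by ordering the children of each vertex at random and forgetting the labels. Its law also has the form \eqref{gibbs}. A contracted edge now has two resolutions, and resampling gives the \emph{rotation chain}, with relaxation time $\tau_n^{\rm ord}$.

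\begin{Theorem}[Lower bound]\label{T:lower}
For every $-2<\beta\le-1$ there are $\kappa,c>0$ such that, for all $n\ge3$,
\[
\tau_n\ge c\,\lambda_n^{1+\kappa}\qquad\text{and}\qquad\tau_n^{\rm ord}\ge c\,\lambda_n^{1+\kappa}.
\]
\end{Theorem}

Take $\beta=-3/2$, so that $\lambda_n$ has order $n^{1/2}$. Ordered trees with $n$ leaves are triangulations of an $(n+1)$-gon, and rooted cladograms are unrooted cladograms with one more leaf. The usual walks always move to a different resolution, which changes the spectral gap by a constant factor. Hence, after renaming $\kappa$, we obtain the following.

\begin{Corollary}\label{C:false}
There are $\kappa,c>0$ such that the simple random walk on triangulations of an $n$-gon by flips, and the simple random walk on $n$-leaf cladograms by nearest-neighbour interchange, both have relaxation time at least $cn^{3/2+\kappa}$.
\end{Corollary}

The same lower bound follows for the mixing times \cite[Chapter 12]{LP}. In the other direction we have the following.

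\begin{Theorem}[Upper bound]\label{T:upper}
For $\beta=-3/2$ there are $\kappa>0$ and $C$ such that $\tau_n\le Cn^{1-\kappa}$. Thus the interchange walk on uniform cladograms has relaxation time between $cn^{3/2+\kappa}$ and $Cn^{2-\kappa}$ steps.
\end{Theorem}

For one natural observable we have bounds in both directions for every $\beta$ in our range. Let $(X_s)$ be the stationary interchange chain, and put $d_n(s):=\Pr(X_s|_{[3]}\ne X_0|_{[3]})$.

\begin{Theorem}[Three leaves]\label{T:three}
For every $-2<\beta\le-1$ there are $\kappa,c,C>0$ such that $d_n(s)\to0$ uniformly for $s\le\lambda_n^{1+\kappa}$, while $d_n(C\lambda_n^2)\ge c$ for all large $n$.
\end{Theorem}

So this time is a power of $n$ for $\beta<-1$, and is polylogarithmic at $\beta=-1$.

\subsection{Why the conjecture fails}
This subsection is heuristic and is not used in the proofs. The path between two macroscopic branchpoints has about $\lambda_n$ edges. Its length $k$ changes by $\pm1$ at a rate proportional to $k$, so it forgets its value in time $\lambda_n$. For uniform trees this suggests $n^{3/2}$ steps.

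But the macroscopic shape changes only when the path shrinks to one edge. The stationary law of $k$ is flat for $k\ll\lambda_n$, so $k$ behaves like the squared modulus of planar Brownian motion, and reaching $0$ costs an extra logarithm. The same obstruction slows the smaller branchpoints whose movement changes $k$, and the delays multiply over scales. Turning a gain at one scale into an exponent by a multiplicative inequality is in the spirit of the resistance estimates of Barlow and Bass \cite{BB}.

\section{Coarse-graining}\label{sec:coarse}

\subsection{The kernel}
Let $4\le m<n$ and $\Lambda:=\lambda_n/\lambda_m$. Throughout this section $\Lambda\ge\Lambda_0$, a large constant. For $x\ge0$ define
\[
u(x):=\min\Bigl\{1,\frac{\log(1+\Lambda x)}{\log(1+\sqrt\Lambda)}\Bigr\}-a\,(1-|2x-5|)_+,
\]
where $a\ge0$ is chosen so that
\begin{equation}\label{balance}
\int_0^\infty(1-u(x))(x-1)e^{-x}\dd x=0.
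\end{equation}
The first term of $u$ equals $1$ for $x\ge\Lambda^{-1/2}$, so $a=O(\Lambda^{-1/2})$. Thus $0\le u\le1$, $u(0)=0$, $u(x)=1$ for $x\ge3$, and
\begin{equation}\label{uprop}
|u'(x)|\le\frac{C}{\log\Lambda}\,\frac{\Lambda}{1+\Lambda x},\qquad p:=\int_0^\infty(1-u(x))e^{-x}\dd x\le C\Lambda^{-1/2}.
\end{equation}

Two inner edges are \emph{neighbours} if they share a vertex; each has at most four neighbours. Given a cladogram $T$ on $[n]$, we produce a cladogram on $[m]$ in three steps.
\begin{enumerate}
\item Give $T$ its random edge lengths and restrict to $[m]$. Call the resulting cladogram $t$. For each inner edge $e$ of $t$, let $x_e$ be its length multiplied by $\lambda_{|e|}$.
\item \emph{Flag} each inner edge $e$ of $t$, independently, with probability $1-u(x_e)$. Let $F$ be the set of flagged edges, and $I(F)$ the set of flagged edges with no flagged neighbour.
\item Resample every edge of $I(F)$, with weights $\pi_m$.
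\end{enumerate}
Write $Kg(T)$ for the expected value of $g$ at the output. The purpose of the flags is to make $Kg$ insensitive to the resolution of short edges. In the language of \cite{BHV}, we interpolate $g$ across the codimension-one faces of tree space.

\begin{Proposition}\label{P:kernel}
If $T$ has law $\pi_n$, then the output has law $\pi_m$. For every $g$,
\[
\cE_n(Kg)\le\frac{C}{\Lambda\log\Lambda}\,\cE_m(g),
\]
where $C$ does not depend on $m$ or $n$.
\end{Proposition}

From now on $T$ has law $\pi_n$. By consistency, $t$ has law $\pi_m$ and, given $t$, the $x_e$ are independent standard exponentials. So, given $t$, the edges are flagged independently with probability $p$. By \eqref{balance}, the mean of $x_e$ remains $1$ when we condition on whether $e$ is flagged.

\subsection{How an edge of the sample is subdivided}
Fix $t$ and an inner edge $e$. Let $\cF_e$ consist of $t$ and the flags of all edges other than $e$. Parametrize $e$ by $[0,x_e]$, starting at the end nearer the root. The branchpoints of $T$ cut this interval into pieces, one for each edge $v$ of $T$ lying on $e$. Let $\xi_v$ be the lengths of these pieces.

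\begin{Lemma}\label{L:gap}
There is $\gamma>1$ with the following property. Given $\cF_e$ and $x_e=x$, and for $0\le s<s+z\le\min(x,7)$, the probability that $(s,s+z)$ contains no branchpoint of $T$ is at most $C(1+\Lambda z)^{-\gamma}$.
\end{Lemma}

\begin{proof}
Put $j=|e|$. First condition on the whole timed tree on $[m]$. In the paintbox construction, follow the block containing the leaves of $e$. By the marking theorem for Poisson processes, its mass is a product of independent factors of two kinds.
\begin{itemize}
\item Along an edge of $t$ with $i$ leaves, there are factors $y$ arriving at rate $y^i\nu(\mathrm dy)$.
\item Where $i$ leaves split and we follow $i'$ of them, there is a factor with the $\operatorname{Beta}(i'+\beta+1,\,i-i'+\beta+1)$ distribution.
\end{itemize}
The other $n-m$ leaves follow the blocks independently according to mass.

Let $\mu$ be the mass of the block at position $s$ on $e$, and let $M$ be the size of the corresponding clade of $T$. Given $\mu$, the variable $M-j$ is $\operatorname{Bin}(n-m,\mu)$. Since $n\ge2m$, this gives $\Ex[1/M\mid\mu]\le2/(n\mu)$. A clade of size $M$ on $e$ sheds leaves at rate $\int(y^j-y^M)\nu(\mathrm dy)=\lambda_M-\lambda_j$. So the probability in the lemma is
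\begin{equation}\label{void}
\Ex\exp\bigl(-z(\lambda_M/\lambda_j-1)\bigr)\le e^7\,\Ex\exp(-z\lambda_M/\lambda_j).
\end{equation}

We next estimate $1/\mu$. Put $\delta_i:=1-\lambda_{i-1}/\lambda_i$. By \eqref{incr}, an edge with $i$ leaves and normalized length $x'$ contributes $e^{\delta_ix'}$ to $\Ex[1/\mu]$. A split from $i$ to $i'$ contributes $(i+\beta-b)/(i'+\beta)$. Hence, given the timed tree on $[m]$,
\[
\Ex[1/\mu]=e^{\delta_js}\,\frac{m+\beta}{j+\beta}\,\prod_{e'}\Bigl(1-\frac b{|e'|+\beta}\Bigr)e^{\delta_{|e'|}x_{e'}}.
\]
The product is over the proper ancestors $e'$ of $e$, including the root edge, whose normalized length is also a standard exponential.

Now average over the $x_{e'}$ given $\cF_e$. They are independent, have mean $1$, and satisfy $\Pr(x_{e'}>r\mid\cF_e)\le Ce^{-r}$. Also $\sup_{i\ge3}\delta_i<1$. So each exponential factor has mean at most $\exp(\delta_i+C\delta_i^2)$, where $i=|e'|\ge3$. The sizes $|e'|$ are distinct.

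Suppose $b>0$. Then $\delta_i=b/i+O(i^{-1-b})$, so the averaged product is bounded by a constant. Thus $\Ex[j/M]\le Cm/n$. Using $e^{-r}\le Cr^{-1/b}$, we bound \eqref{void} by
\[
Cz^{-1/b}\,\Ex[j/M]\le Cz^{-1/b}m/n\le C(\Lambda z)^{-1/b}.
\]
We can take $\gamma=1/b$.

Suppose $b=0$. Then $\delta_i\le1/(i-1)$, so the averaged product is at most $Cm$, and $\Ex[1/M]\le Cm^2/n$. Since $\Lambda\ge\Lambda_0$, we have $m\le n^{1/8}$. Therefore $\Pr(M<\sqrt n)\le Cn^{-1/4}\le C\Lambda^{-2}$. When $M\ge\sqrt n$ we have $\lambda_M/\lambda_j\ge\Lambda/3$. So \eqref{void} is at most $Ce^{-\Lambda z/3}+C\Lambda^{-2}$, and we can take $\gamma=2$.
\end{proof}

Call $e$ \emph{bare} if it consists of a single edge of $T$. Define
\[
Z_e:=\sum_{v\text{ on }e}\bigl(u(x_e)-u(x_e-\xi_v)\bigr)^2.
\]

\begin{Lemma}\label{L:Z}
We have
\[
\Pr(e\text{ is bare}\mid\cF_e)\le\frac C\Lambda,\qquad\Ex[Z_e\mid\cF_e]\le\frac C{\Lambda\log\Lambda}.
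\]
\end{Lemma}

\begin{proof}
Given $\cF_e$, the variable $x=x_e$ is a standard exponential. The first bound follows by integrating Lemma \ref{L:gap}, with $s=0$ and $z=\min(x,7)$. For the second we consider three kinds of terms.

Let $x\le7$ and $\xi_v\le x/2$. By \eqref{uprop}, these terms sum to at most
\[
\frac{C}{\log^2\Lambda}\,\frac{\Lambda^2}{(1+\Lambda x)^2}\sum_v\xi_v^2.
\]
The sum $\sum\xi_v^2$ is the area of the set of pairs of points in $[0,x]$ not separated by a branchpoint. By Lemma \ref{L:gap} its mean is at most $Cx/\Lambda$. The total contribution is at most
\[
\frac C{\log^2\Lambda}\int_0^7\frac{\Lambda x}{(1+\Lambda x)^2}\dd x\le\frac C{\Lambda\log\Lambda}.
\]

Let $x\le7$ and $\xi_v>x/2$. There is at most one such piece, and it covers $(x/4,x/2)$ or $(x/2,3x/4)$. The contribution is at most
\[
\frac C{\log^2\Lambda}\int_0^7\frac{\log^2(1+\Lambda x)}{(1+\Lambda x)^\gamma}\dd x\le\frac C{\Lambda\log^2\Lambda}.
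\]

Let $x>7$. A term vanishes unless $\xi_v>x-3$, and then the piece covers $(3,4)$. The contribution is at most $C\Lambda^{-\gamma}$.
\end{proof}

\subsection{Resampling the flagged edges}
An interchange changes one clade, so we may identify the edges before and after it. By \eqref{gibbs}, resamplings at edges that are not neighbours commute. For a set $I$ of such edges write $P_I=\prod_{e\in I}P_e$, and put
\[
\Psi(t,F):=P_{I(F)}g(t).
\]
An interchange at $e$ preserves the set of neighbours of $e$, and changes the neighbour relation only among these neighbours. If $e\in I(F)$, they are all unflagged. So the interchange preserves $I(F)$, and also the set $N_{e'}$ of flagged neighbours of every edge $e'$.

Let $\cG$ consist of $F$ and the tree $t$ with the edges of $I(F)$ contracted. It follows that, given $\cG$, the resolutions at the edges of $I(F)$ are independent with their resampling laws. Thus step (3) preserves the law of $(t,F)$, which proves the first claim of Proposition \ref{P:kernel}.

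Write $F^+_e=F\cup\{e\}$ and $F^-_e=F\setminus\{e\}$. The following quantities are $\cF_e$-measurable:
\[
D_e:=\Psi(t,F^-_e)-\Psi(t,F^+_e),\qquad D'_e:=(1-P_e)\Psi(\cdot,F^+_e)(t).
\]

\begin{Lemma}\label{L:flags}
We have $\Ex\sum_eD_e^2\le C\,\cE_m(g)$ and $\Ex\sum_e(D_e')^2\le4p\,\cE_m(g)$.
\end{Lemma}

\begin{proof}
An $\cF_e$-measurable term has the same mean if we multiply it by $p^{-1}1_{\{e\in F\}}$, or by $(1-p)^{-1}1_{\{e\notin F\}}$.

Consider first the terms with $N_e=\emptyset$, and insert the first factor. Then $e\in I(F)$ and $D_e=P_{I(F)\setminus\{e\}}(g-P_eg)$. By Jensen's inequality given $\cG$, these terms contribute at most
\[
p^{-1}\,\Ex\sum_{e\in I(F)}(g-P_eg)^2\le\cE_m(g).
\]

For the terms with $N_e\ne\emptyset$ insert the second factor. Then $D_e=P_{I(F)}g-P_{I(F)\setminus N_e}g$. The Efron--Stein inequality gives
\[
\Ex[D_e^2\mid\cG]\le\sum_{e'\in N_e\cap I(F)}\Ex[(g-P_{e'}g)^2\mid\cG].
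\]
Each $e'$ has at most four neighbours, so these terms contribute at most $4p(1-p)^{-1}\cE_m(g)$.

Finally, $D'_e=0$ if $N_e=\emptyset$. If $e\in F$ and $N_e\ne\emptyset$, then $I(F)$ contains neither $e$ nor its neighbours, and does not depend on the resolution of $e$. So $D'_e=P_{I(F)}(g-P_eg)$, and Jensen's inequality gives
\[
\Ex\sum_e(D'_e)^2\le p^{-1}\,\Ex\sum_{e\in F,\ N_e\ne\emptyset}(g-P_eg)^2\le4p\,\cE_m(g).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{P:kernel}}
Let $\Ex_F$ denote the average over the flags given the timed tree, and put $G:=\Ex_F\Psi(t,F)$. Thus $Kg(T)=\Ex[G\mid T]$.

For each inner edge $v$ of $T$ we choose a variable $G^v$ that depends only on $T/v$ and the lengths of the edges other than $v$. Those lengths have the same law for the three resolutions of $v$, so $\Ex[G^v\mid T]$ is a function of $T/v$. Since $P_v$ is the orthogonal projection on such functions,
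\begin{equation}\label{Gv}
\cE_n(Kg)\le\Ex\sum_v(G-G^v)^2.
\end{equation}
Consider the three child clades of the contracted vertex of $T/v$.

\emph{Case 1: one of them misses $[m]$.} If $v$ is given length zero, then the timed tree on $[m]$ does not depend on the resolution. Let $G^v$ be the value of $G$ at this timed tree. Then $G^v=G$ unless $v$ lies on an inner edge $e$ of $t$. In that case, since $G$ is affine in $u(x_e)$,
\[
G-G^v=\bigl(u(x_e)-u(x_e-\xi_v)\bigr)\,\Ex_FD_e.
\]

\emph{Case 2: all three meet $[m]$.} Then $v$ is the whole of a bare inner edge $e$ of $t$. Let $G^v:=\Ex_F[P_e\Psi(\cdot,F_e^+)(t)]$, which does not depend on the resolution or the length of $e$. As $\xi_v=x_e$ and $u(0)=0$,
\[
G-G^v=\bigl(u(x_e)-u(x_e-\xi_v)\bigr)\,\Ex_FD_e+\Ex_FD'_e.
\]

Substitute in \eqref{Gv} and use Jensen's inequality for $\Ex_F$:
\[
\cE_n(Kg)\le2\,\Ex\sum_eZ_eD_e^2+2\,\Ex\sum_e1_{\{e\text{ bare}\}}(D_e')^2.
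\]
Condition each term on $\cF_e$. Lemmas \ref{L:Z} and \ref{L:flags} give
\[
\cE_n(Kg)\le C\Bigl(\frac1{\Lambda\log\Lambda}+\frac p\Lambda\Bigr)\cE_m(g),
\]
and $p\le C\Lambda^{-1/2}$. \qed

\section{Slow functions}\label{sec:iterate}

\subsection{Iterating the kernel}

\begin{Proposition}\label{P:slow}
There is $\kappa_1>0$ with the following property. Let $h(T)\in[0,1]$ be a fixed function of $T|_{[4]}$, and let $\eps>0$. For all large $n$ there is a function $f_n$ with values in $[0,1]$ such that
\[
\Ex|f_n-h|\le\eps,\qquad\cE_n(f_n)\le C_\eps\,\lambda_n^{-1-\kappa_1}.
\]
\end{Proposition}

\begin{proof}
Choose $\Lambda_1\ge\max(\Lambda_0,2)$ so that the constant in Proposition \ref{P:kernel} satisfies $C/\log\Lambda_1\le1/2$. Let $R$ be large. Put $n_0=n$, and let $n_{i+1}$ be the largest integer with $\lambda_{n_{i+1}}\le\lambda_{n_i}/\Lambda_1$. Stop at the first $r$ with $\lambda_{n_r}\le R$. The increments of $\lambda$ are bounded, so each ratio $\lambda_{n_i}/\lambda_{n_{i+1}}$ lies in $[\Lambda_1,2\Lambda_1]$. Hence
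\[
\lambda_{n_r}\ge\frac R{2\Lambda_1},\qquad r\ge\frac{\log(\lambda_n/R)}{\log(2\Lambda_1)}.
\]
Apply the kernels from $n_0$ to $n_1$, from $n_1$ to $n_2$, and so on. Let $f_n(T)$ be the expected value of $h$ at the final output. Since $n_r$ is bounded in terms of $R$, Proposition \ref{P:kernel} gives
\[
\cE_n(f_n)\le2^{-r}\,\frac{\lambda_{n_r}}{\lambda_n}\,\cE_{n_r}(h)\le C_R\,\lambda_n^{-1-\kappa_1},\qquad\kappa_1:=\frac{\log2}{\log(2\Lambda_1)}.
\]

At stage $i\ge1$, the tree about to be resampled has law $\pi_{n_i}$. The resampling can change its restriction to $[4]$ only if it has an inner edge whose three child clades, after contraction, all meet $[4]$. This means that an inner edge of the restriction to $[4]$ is bare. By Lemma \ref{L:Z} with $m=4$, that has probability at most $C/\lambda_{n_i}$. Summing over $i$ gives $\Ex|f_n-h|\le C\Lambda_1/R$, which is at most $\eps$ for large $R$.
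\end{proof}

\subsection{Proof of Theorem \ref{T:lower}}
Let $h$ be the indicator that $T|_{[4]}$ is \emph{balanced}, meaning that its first split is $2+2$. Average $f_n$ and $h$ over all permutations of the labels, obtaining $\bar f_n$ and $H_n$. By convexity,
\[
\cE_n(\bar f_n)\le C_\eps\lambda_n^{-1-\kappa_1},\qquad\Ex(\bar f_n-H_n)^2\le\eps.
\]

Let $H$ be the probability that $T|_{[4]}$ is balanced, given the paintbox. It is also the conditional mean of $H_n$, so $\var H_n\ge\var H$. To see that $\var H>0$, put $q=\Ex H>0$ and consider the conditional mean of $H$ given the paintbox up to time $s$. When a block of mass $\mu$ splits in proportions $y:1-y$, this martingale jumps by
\[
\mu^4\bigl(6y^2(1-y)^2+q(y^4+(1-y)^4-1)\bigr),
\]
which is nonzero for almost every $y$. So $H$ is not constant.

Choosing $\eps$ small gives $\var\bar f_n\ge c$, and the bound on $\tau_n$ follows.

The function $\bar f_n$ depends only on the unlabelled, unordered shape, so it is also a function on ordered trees, with the same variance. Its Dirichlet form for the rotation chain is at most $\cE_n(\bar f_n)$. Indeed $P_v\bar f_n$ is a function of the contracted ordered tree, and the rotation chain projects orthogonally on such functions. This proves the bound on $\tau_n^{\rm ord}$. \qed

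\subsection{Proof of Theorem \ref{T:three}}
For any $f$ we have $\Ex(f(X_s)-f(X_0))^2\le2s\,\cE_n(f)$. Apply this with the functions of Proposition \ref{P:slow}, taking for $h$ the indicators of the three possible values of $T|_{[3]}$. We get $d_n(s)\le C\eps+C_\eps s\lambda_n^{-1-\kappa_1}$. This proves the first claim for any $\kappa<\kappa_1$.

For the second claim we use canonical paths. Let $h$ be the indicator that $\{1,2\}$ is a clade of $T|_{[3]}$, so $\Ex h=1/3$. When $h=1$, let $B_1\ni1$ and $B_2\ni2$ be the two clades created when $1$ and $2$ separate, and let $B_3\ni3$ be the clade created when $3$ separates from them. Let $k$ be the number of branchpoints strictly between these two splits.

By the paintbox construction each $|B_i|/n$ has a positive limit. Also $\Ex[k\mid h=1]\le\lambda_n/\lambda_2$. So there is a constant $L$ such that the event
\[
\mathcal A:=\{h=1,\ \min_i|B_i|\ge n/L,\ k\le L\lambda_n\}
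\]
has probability at least $1/6$ for large $n$.

On $\mathcal A$, let $\Phi T$ be obtained by exchanging $B_2$ and $B_3$. The map $\Phi$ is injective and $h(\Phi T)=0$. We reach $\Phi T$ in $2k+1$ interchanges: slide $B_2$ towards the root until it is next to $B_3$, swap them, and slide $B_3$ to the old place of $B_2$.

Each tree on this path differs from $T$ in at most $k+1$ clades, all containing $B_1$. For $j,j'\in[n/L,n]$ we have $w(j)/w(j')=1+O(1/\lambda_n)$. So by \eqref{gibbs} all trees on the path have probability comparable to $\pi_n(T)$. A given interchange lies on $O(\lambda_n)$ of the paths, since $T$ can be recovered from the current tree and the distance that the moving clade has to slide down towards leaf $1$. By the Cauchy--Schwarz inequality,
\[
\Ex[(f(T)-f(\Phi T))^2;\mathcal A]\le C\lambda_n^2\,\cE_n(f)
\]
for every $f$.

Take $f(T)=\Ex[h(X_s)\mid X_0=T]$. The spectral theorem gives $\cE_n(f)\le1/s$ and $\Ex(f-h)^2\le d_n(s)$. Therefore
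\[
\tfrac16\le\Ex[(h(T)-h(\Phi T))^2;\mathcal A]\le C\lambda_n^2/s+Cd_n(s).
\]
Take $s$ to be a large multiple of $\lambda_n^2$. \qed

\section{The upper bound for uniform cladograms}\label{sec:upper}

In this section $\beta=-3/2$. We regard the root as an extra leaf and work with uniform \emph{unrooted} cladograms on $[n]$. Inner edges are those not incident to a leaf. We keep the notation $\cE_n$, and write $\sigma_n=\tau_{n-1}$ for the relaxation time, with $\sigma_n=0$ for $n\le3$.

The proof has two parts. First we control the part of a function that can be seen from a fixed number of leaves. Then we show that the remainder is governed by smaller trees.

\subsection{Functions seen from a small sample}

\begin{Proposition}\label{P:sample}
There is $\kappa_2>0$ such that, for $4\le m\le n$ and all $f$,
\[
\var\Ex\bigl[f\bigm|T|_{[m]}\bigr]\le C_m\,n^{1-\kappa_2}\,\cE_n(f).
\]
\end{Proposition}

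We use R\'emy's growth algorithm \cite{Remy} in continuous time. Every edge receives, at rate $1$, a new pendant leaf with the next unused label. Start from a tree $t$ on $[m]$ and run for time $\log(1/\eps)$, obtaining a tree $T$ with $N$ leaves. For a bounded function $f$ on cladograms of all sizes, put $Uf(t):=\Ex f(T)$.

The number $N-m$ is negative binomial. Each tree with $i$ new leaves that restricts to $t$ has probability
\[
\wt(T)=\eps^{2m-3}\,\frac1{i!}\Bigl(\frac{1-\eps^2}2\Bigr)^i.
\]
In particular, interchanges preserve $\wt$. From this product form, each edge of $t$ independently carries $k$ \emph{side-branches} with probability $\eps(1-\eps)^k$. The side-branches are independent binary Galton--Watson trees, in which a vertex has two children with probability $(1-\eps)/2$.

\begin{Lemma}\label{L:flow}
There is $\delta(\eps)$, tending to $0$ as $\eps\to0$, such that for all $m\ge4$
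\[
\cE_m(Uf)\le\delta(\eps)\,\eps^{-2}\,\Ex\,\cE_N(f).
\]
\end{Lemma}

\begin{proof}
A \emph{flow} assigns an amplitude $\theta(T,T')$ to ordered pairs of trees that differ by one interchange. Its \emph{value} and \emph{energy} are
\[
\sum\wt(T)\,\theta(T,T')\bigl(f(T)-f(T')\bigr)\qquad\text{and}\qquad\sum\wt(T)\,\theta(T,T')^2.
\]
Let $t_1,t_2$ be two resolutions of an edge $e$, and let $A$ be an edge adjacent to $e$. We construct a flow with value $Uf(t_1)-Uf(t_2)$ and energy $o(\eps^{-2})$, uniformly in $t_1,t_2$. It uses only interchanges at edges of $T$ lying on $A$ or $e$, in trees that restrict to $t_1$ or $t_2$.

This suffices. An interchange at $v$ satisfies $(f(T)-f(T'))^2\le6P_v[(f-P_vf)^2](T)$, and a given pair $(T,v)$ is used by a bounded number of these flows. So the lemma follows from the Cauchy--Schwarz inequality by summing over $t_1,t_2,e$.

\smallskip\noindent
\emph{Step 1. A flow with energy of order $\eps^{-2}$.}
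Let $M$ be the third edge of $t_1$ at the vertex where $A$ meets $e$. Let $k_A$ and $l$ be the numbers of side-branches on $A$ and $e$. The \emph{main move} slides $M$ past the first side-branch on $e$, changing $(k_A,l)$ to $(k_A+1,l-1)$.

Repeat the main move until $l=0$, make the interchange at $e$, and continue with the reverse of the same procedure for $t_2$. A tree with counts $(k_A,l)$ is reached from $k_A+1$ starting trees, all of the same weight. So this flow has amplitude $k_A+1$, and its value is $Uf(t_1)-Uf(t_2)$.

The interchanges at $e$ have energy $\Ex[(k_A+1)^2;\,l=0]=O(\eps^{-1})$. It remains to reduce the energy of the main moves. By symmetry we consider only those for $t_1$.

\smallskip\noindent
\emph{Step 2. Flows with value zero.}
A \emph{tag} is a vertex in a side-branch on $A$ or $e$. Its \emph{depth} $s$ is its distance from the top vertex of that side-branch, and the path joining them is the \emph{stem}. A tagged tree has \emph{type} $(k,l,i,s)$ if $A$ and $e$ carry $k$ and $l$ untagged side-branches, and the tagged side-branch is the $|i|$th from $M$. We take $i<0$ on $A$ and $i>0$ on $e$.

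For $d\ge1$ and $k,l>d$, perform the following operations on a tagged tree of type $(k,l,-d,s)$.
\begin{enumerate}
\item Make the main move. The type becomes $(k+1,l-1,-d-1,s)$.
\item Merge the tagged branch with its neighbour on the side of $M$. The type becomes $(k,l-1,-d,s+1)$.
\item Slide the tagged branch past $M$, one interchange at a time, to reach type $(k,l-1,d,s+1)$.
\item Move the top subtree hanging from the stem onto $e$, on the side away from $M$. The type becomes $(k,l,d,s)$.
\item Slide the tagged branch back, to reach type $(k,l,-d,s)$.
\end{enumerate}
Each interchange here is a weight-preserving bijection between the tagged trees of two types, and the sequence of types is closed. So giving amplitude $1$ to each of these interchanges, summing over all tagged trees of the initial type, and forgetting the tags produces a flow with value zero.

Fix $J$ and put $L=2^{J+2}$. For $j\in\{2,4,\dots,2^J\}$ define
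\[
a_j(d):=j^{-1}1_{\{j\le d<2j\}},\qquad b_j(s):=j^{-2}(j-|s-j|)_+.
\]
Both are probability vectors. Moreover $b_j\le1/j$ and $|b_j(s)-b_j(s-1)|\le j^{-2}$. Subtract from the flow of Step 1 the zero-value flows just constructed, with coefficients
\[
(k+2)\,1_{\{k,l\ge L\}}\;\frac1J\sum_ja_j(d)\,b_j(s).
\]

\smallskip\noindent
\emph{Step 3. The energy.}
We let $\eps\to0$ with $J$ fixed. Trees with $k_A\le L+1$ or $l\le L+1$ have probability $O_J(\eps)$ and contribute energy $O_J(\eps^{-1})$. We disregard them below.

Let $N_j$ be the number of vertices of depth at most $2j+1$ in a side-branch. The generation sizes of a critical or subcritical binary branching process have second moments $O(1+s)$, so $\|N_j\|_2\le Cj^{3/2}$.

Operation (1) changes the amplitude of the main move to
\[
(k_A+1)\Bigl(1-\frac1J\sum_j\chi_j\Bigr).
\]
Here $\chi_j$ is the sum of $a_j(d)b_j(s)$ over all tags on $A$, where $-d$ is the position of the tag and $s$ is its depth. Different $\chi_j$ involve different side-branches, so they are independent. They satisfy
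\[
\Ex\chi_j=\sum_sb_j(s)(1-\eps)^s\to1,\qquad\var\chi_j\le j\cdot j^{-4}\,\Ex N_j^2\le C.
\]
So this part has energy at most $(C/J+o(1))\eps^{-2}$.

Now consider the interchanges in operations (2)--(5) that occur at distance $i$ from $M$, counted in side-branches. They arise only from scales $j\ge i/2-1$. Operations (2) and (4) have coefficient at most $(k_A+2)J^{-1}j^{-2}$ per tag.

Operations (3) and (5) traverse the same interchanges in opposite directions. For a tag of current depth $s$, their coefficients contain the factors $b_j(s-1)$ and $b_j(s)$ respectively, and are otherwise equal. After summing over $d$, the net coefficient is again at most $(k_A+2)J^{-1}j^{-2}$ per tag.

Each such interchange involves at most two side-branches. We count each one from the side where those branches are separate, so that they are independent Galton--Watson trees, independent of $k_A$. The $L^2$ norm of the amplitude at distance $i$ is then at most
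\[
\frac C{\eps J}\sum_{j\ge i/2-1}j^{-2}\|N_j\|_2\le\frac C{\eps J\sqrt{1+i}}.
\]
Squaring and summing over $i\le L$ gives energy at most $C/(\eps^2J)$.

The total energy is at most $(C/J+o(1))\eps^{-2}$, and $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sample}]
Fix $\eps$ with $\delta(\eps)\le1/2$, and let $r$ be the least integer with $\eps^{-2r}\ge n$. Extend $f$ by putting $\tilde f(T)=f(T|_{[n]})$ if $T$ has at least $n$ leaves, and $\tilde f=0$ otherwise. Only interchanges at bare edges change $T|_{[n]}$, so $\cE_N(\tilde f)\le\cE_n(f)$ for every $N$.

Let $N$ be the size at time $r\log(1/\eps)$. The size process is independent of the choices of edges, so
\[
U^r\tilde f(t)=\Pr(N\ge n)\;\Ex\bigl[f\bigm|T|_{[m]}=t\bigr].
\]
Since $\eps^{2r}N$ has a gamma limit, $\Pr(N\ge n)\ge c_m$. Iterating Lemma \ref{L:flow} gives
\[
\cE_m(U^r\tilde f)\le2^{-r}\eps^{-2r}\cE_n(f)\le Cn^{1-\kappa_2}\cE_n(f),
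\]
with $\kappa_2=\log2/\log(\eps^{-2})$. Finally use $\sigma_m<\infty$.
\end{proof}

\subsection{Splitting at a random branchpoint}
We use the decomposition of Aldous \cite{recursive}; the central triangle plays a similar role for triangulations in \cite{EF}. Choose three distinct leaves uniformly. Let $\Delta=(A_1,A_2,A_3)$ be the leaf sets of the three branches at their branchpoint, in the order of the chosen leaves. Given $\Delta$, the branches are independent uniform trees with $|A_i|+1$ leaves.

A \emph{gap eigenfunction} is an eigenfunction for the eigenvalue $1/\sigma_n$, with mean $0$ and norm $1$. All norms below are $L^2$ norms.

\begin{Proposition}\label{P:dichotomy}
There are $m$ and $c>0$ such that, for all large $n$, some gap eigenfunction $f$ satisfies
\[
\bigl\|\Ex[f\mid\Delta]\bigr\|^2\le\tfrac14\qquad\text{or}\qquad\bigl\|\Ex\bigl[f\bigm|T|_{[m]}\bigr]\bigr\|^2\ge c.
\]
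\end{Proposition}

\begin{proof}
Let $f$ be a gap eigenfunction, and put $\phi(\Delta)=\Ex[f\mid\Delta]$. This function is symmetric in the three parts. Let $\Delta'$ be a second copy of $\Delta$, independent of it given $T$. Since $\|\phi\|^2=\Ex[f\phi(\Delta)]$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gram}
\|\phi\|^4\le\Ex[\phi(\Delta)\phi(\Delta')].
\end{equation}
Given $T$ and $\Delta$, the two branchpoints coincide with probability
\[
\frac{6|A_1||A_2||A_3|}{n(n-1)(n-2)}\le\frac29+o(1).
\]
This event contributes at most $(2/9+o(1))\|\phi\|^2$ to \eqref{gram}.

If the branchpoints differ, then one branch of each contains the other. By symmetry the remaining contribution is $9$ times the contribution of the event that both of these are the third branches. This is the event that $V:=A_1\cup A_2$ and $V':=A_1'\cup A_2'$ are disjoint. Write
\[
v=|V|,\qquad v'=|V'|,\qquad g=n-v-v',\qquad\bar\phi(V)=\Ex[f\mid V].
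\]
Let $r_i=(2i-3)!!$ be the number of rooted cladograms with $i$ leaves. Counting trees shows that, on this event, the law of $(\Delta,\Delta')$ has density $r_{g+1}r_{n-1}/(r_{n-v}r_{n-v'})$ with respect to the product of its marginals. So the remaining contribution is
\begin{equation}\label{off}
9\sum_{v,v'}\Pr(|V|=v)\Pr(|V|=v')\,Q_n(v,v')\;\Ex_{v,v'}[\bar\phi(V)\bar\phi(V')].
\end{equation}
Here $\Ex_{v,v'}$ is the average over disjoint pairs of the given sizes, and
\[
Q_n(v,v')=\frac{r_{g+1}r_{n-1}}{r_{n-v}r_{n-v'}}\cdot\frac{(n-v)!\,(n-v')!}{g!\,n!}.
\]
By Stirling's formula, $Q_n$ is at most a constant times
\begin{equation}\label{Q}
(1-v/n)^{3/2}(1-v'/n)^{3/2}\bigl((g+1)/n\bigr)^{-1/2},
\end{equation}
and is asymptotic to \eqref{Q} uniformly when $g/n$ is bounded below. Similarly $\Pr(|V|=v)\le C(n(n-v))^{-1/2}$. Thus, for each $v$,
\[
\sum_{v':\,g\le2\eta n}\Pr(|V|=v')\,Q_n(v,v')\le C\sqrt\eta
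\]
when $n\ge1/\eta$. Using $2|\bar\phi(V)\bar\phi(V')|\le\bar\phi(V)^2+\bar\phi(V')^2$, the terms of \eqref{off} with $g\le2\eta n$ total at most $C\sqrt\eta\,\|\phi\|^2$ in absolute value.

Fix $\eta$ small. Take a continuous function $\psi$ with values in $[0,1]$, equal to $0$ on $[0,\eta]$ and to $1$ on $[2\eta,1]$. Let $\Sigma$ be \eqref{off} with the extra factor $\psi(g/n)$. For large $n$ we have shown
\begin{equation}\label{reduced}
\|\phi\|^4\le0.23\,\|\phi\|^2+\Sigma.
\end{equation}
Fix $k$ with $(1-\eta)^{k/2}\le0.01$. The chain commutes with permutations of the labels, and we distinguish two cases.

\smallskip\noindent
\emph{Case 1: for every $k$-set $S$, the function $f$ is orthogonal to all functions invariant under the permutations fixing $S$ pointwise.}
Then, on sets $V$ of any given size, $\bar\phi$ is orthogonal to all functions of $V\cap S$.

Recall that the functions on $v$-subsets are the orthogonal sum, over $d$, of the spaces spanned by the products
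\[
\prod_{i\le d}(1_{\{y_i\in V\}}-1_{\{z_i\in V\}}),
\]
where the $2d$ points are distinct; see \cite{Filmus}. Functions in the $d$th space have degree $d$, so they lie in the span of the functions of $V\cap S$ with $|S|=d$. Only components with $d>k$ therefore occur in $\bar\phi$.

For a uniform disjoint pair, conditioning such a product on $V'$ gives the same product for $V'$, multiplied by $(-1)^d\prod_{i<d}(v-i)/(n-v'-i)$. So the singular value on the $d$th space is at most $\varrho^d$, where
\[
\varrho^2=\frac{vv'}{(n-v)(n-v')}\le1-\frac gn.
\]
It follows that $|\Sigma|\le(1-\eta)^{k/2}\|\phi\|^2$. Then \eqref{reduced} gives $\|\phi\|^2\le0.24$.

\smallskip\noindent
\emph{Case 2: this fails for some $S$.}
Average $f$ over the permutations fixing $S$, normalize, and relabel. We may thus assume that the gap eigenfunction $f$ is invariant under all permutations fixing $[k]$ pointwise. Then $\bar\phi$ is a function of $Y:=(|V|/n,\,V\cap[k])$, and
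\[
\Sigma=\Ex[\bar\phi(Y)\,\bar\phi(Y')\,\Theta_n(Y,Y')]
\]
for \emph{independent} copies $Y,Y'$.

The kernel $\Theta_n$ is $9\psi Q_n$ times a likelihood ratio for the traces on $[k]$. This ratio vanishes unless the traces are disjoint. For disjoint traces of sizes $s,s'$ it equals
\[
\frac{(g)_{k-s-s'}\,(n)_k}{(n-v)_{k-s}\,(n-v')_{k-s'}},
\]
in falling factorial notation. Hence $\Theta_n$ converges uniformly to a continuous function on $([0,1]\times2^{[k]})^2$.

Approximate this limit uniformly, within $0.005$, by a finite linear combination of products $q(Y)q'(Y')$, where each factor has the form
\[
q(Y)=(|V|/n)^i\,1_{\{V\cap[k]=S\}}.
\]
Then for large $n$ we have $|\Sigma|\le0.01\|\phi\|^2+C\sum_q(\Ex[fq(Y)])^2$, with a fixed finite sum.

The factor $(|V|/n)^i$ is the probability that $i$ further random leaves all lie in $V$. Except with probability $O(1/n)$, these leaves and the three leaves defining $\Delta$ are distinct and outside $[k]$. By the invariance of $f$ we may replace them by $k+1,\dots,k+i+3$. Thus $\Ex[fq(Y)]$ is, up to $O(1/n)$, the mean of $f$ times an indicator that depends only on $T|_{[k+i+3]}$. So for a fixed $m$, \eqref{reduced} gives
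\[
\|\phi\|^4\le0.24\,\|\phi\|^2+C\,\bigl\|\Ex\bigl[f\bigm|T|_{[m]}\bigr]\bigr\|^2+o(1).
\]
If $\|\phi\|^2>1/4$, then $\|\phi\|^4-0.24\|\phi\|^2\ge1/400$, and the second alternative follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:upper}}
For an inner edge $e$ of $T$, let $n(e)=|A_i|$ if $e$ is an inner edge of the $i$th branch. Let $n(e)=0$ if $e$ is incident to the branchpoint. We claim that, for every $T$ and $e$,
\begin{equation}\label{57}
\Ex[n(e)\mid T]\le\tfrac57n+O(1).
\end{equation}

Root $T$ at the midpoint of $e$. The branchpoint of the three chosen leaves is the lower branchpoint of their rooted subtree. The ratio $n(e)/n$ is at most the probability that a fourth random leaf does not descend from that point. Condition on the rooted shape spanned by four distinct random leaves. The fourth leaf descends from the point with probability $1/2$ if this shape is a comb, and with probability $0$ if it is balanced.

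In any rooted binary tree, four independent uniform leaves are distinct and balanced with probability at most $3/7$ (see also \cite{CSW}). This follows by induction on the tree from the inequality
\[
6y^2(1-y)^2+\tfrac37\bigl(y^4+(1-y)^4\bigr)\le\tfrac37\qquad(0\le y\le1).
\]
So the fourth leaf descends from the point with probability at least $2/7-O(1/n)$, which proves \eqref{57}.

Since $5/7<3/4$, we can choose $\alpha\in[1-\kappa_2,1)$ with $(5/7)^\alpha<3/4$. We prove $\sigma_n\le Rn^\alpha$ by induction, where $R$ is large enough to cover all small $n$. For large $n$, take $f$ from Proposition \ref{P:dichotomy}.

If the second alternative holds, then Proposition \ref{P:sample} gives
\[
\sigma_n=1/\cE_n(f)\le Cn^{1-\kappa_2}\le Rn^\alpha.
\]
If the first holds, apply the Poincar\'e inequality to the product of the three branches, each of which has at most $n-1$ leaves. By the induction hypothesis, Jensen's inequality and \eqref{57},
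\[
\tfrac34\le\Ex\var(f\mid\Delta)\le\max_{T,e}\Ex[\sigma_{n(e)+1}\mid T]\;\cE_n(f)\le R\bigl(\tfrac57n+C\bigr)^\alpha\sigma_n^{-1}.
\]
For large $n$ this again gives $\sigma_n\le Rn^\alpha$. \qed

\section{Final remarks}\label{sec:final}

\noindent({\bf a}) The exponents $\kappa$ produced by our proofs are small, and we have not computed them. We have not shown that $\log\tau_n/\log n$ converges. For uniform cladograms, Theorems \ref{T:lower} and \ref{T:upper} place all its limit points strictly between $1/2$ and $1$, and we have no candidate for the limit.

\smallskip\noindent({\bf b}) We do not improve the upper bound of \cite{AFST} for triangulations. The flows in Lemma \ref{L:flow} do not respect the planar order, and the flip walk may have a different exponent from the interchange walk.

\smallskip\noindent({\bf c}) For the critical tree, Theorem \ref{T:three} suggests that $\tau_n$ grows like a power of $\log n$. We have proved the lower bound $(\log n)^{1+\kappa}$ for $\tau_n$, but a polylogarithmic upper bound only for the three-leaf observable.

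\smallskip\noindent({\bf d}) Proposition \ref{P:slow} shows that any fixed function of four leaves is well approximated by functions whose Dirichlet form is $o(1/\lambda_n)$. So on the time scale $\lambda_n$ predicted by the conjecture, the relationships within such a sample are frozen. A continuum limit of the chain, if there is one, must run on a longer time scale.

\begin{thebibliography}{99}

\bibitem{circle} D. Aldous. Triangulating the circle, at random. \emph{Amer. Math. Monthly} 101 (1994), 223--233.

\bibitem{recursive} D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. \emph{Ann. Probab.} 22 (1994), 527--545.

\bibitem{clad} D. Aldous. Probability distributions on cladograms. In \emph{Random Discrete Structures}, IMA Vol. Math. Appl. 76, Springer, 1996, 1--18.

\bibitem{leaf} D. Aldous. Mixing time for a Markov chain on cladograms. \emph{Combin. Probab. Comput.} 9 (2000), 191--204.

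\bibitem{OP} D. Aldous. Mixing times for the branch-rotation chain on cladograms (or the triangulation walk). Open problem on the author's web page, 2003.

\bibitem{AJ} D. J. Aldous and S. Janson. The critical beta-splitting random tree III: The exchangeable partition representation and the fringe tree. arXiv:2412.09655.

\bibitem{AFST} V. L. Alev, D. Frishberg, M. Sarantis and P. Tetali. Faster mixing for triangulations via transport flows. Preprint, 2026.

\bibitem{BB} M. T. Barlow and R. F. Bass. On the resistance of the Sierpi\'nski carpet. \emph{Proc. Roy. Soc. London Ser. A} 431 (1990), 345--360.

\bibitem{Bertoin} J. Bertoin. \emph{Random Fragmentation and Coagulation Processes}. Cambridge Univ. Press, 2006.

\bibitem{BHV} L. J. Billera, S. P. Holmes and K. Vogtmann. Geometry of the space of phylogenetic trees. \emph{Adv. Appl. Math.} 27 (2001), 733--767.

\bibitem{BCM} A. Brandenberger, B. Chin and E. Mossel. Extremal subtrees of critical beta-splitting trees. arXiv:2609.24973.

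\bibitem{CSW} \'E. Czabarka, L. A. Sz\'ekely and S. Wagner. Inducibility in binary trees and crossings in random tanglegrams. \emph{SIAM J. Discrete Math.} 31 (2017), 1732--1750.

\bibitem{EF} D. Eppstein and D. Frishberg. Improved mixing for the convex polygon triangulation flip walk. In \emph{Proc. ICALP 2023}.

\bibitem{FT} V. F\'eray and L. Teyssier. The Aldous chain on cladograms mixes in order $n^2$ steps. arXiv:2609.16955.

\bibitem{Filmus} Y. Filmus. An orthogonal basis for functions over a slice of the Boolean hypercube. \emph{Electron. J. Combin.} 23 (2016), P1.23.

\bibitem{HMPW} B. Haas, G. Miermont, J. Pitman and M. Winkel. Continuum tree asymptotics of discrete fragmentations and applications to phylogenetic models. \emph{Ann. Probab.} 36 (2008), 1790--1837.

\bibitem{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, 2nd ed. Amer. Math. Soc., 2017.

\bibitem{Ma} H. Ma. The height of discrete-time critical beta-splitting trees. arXiv:2609.14329.

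\bibitem{MPW} P. McCullagh, J. Pitman and M. Winkel. Gibbs fragmentation trees. \emph{Bernoulli} 14 (2008), 988--1002.

\bibitem{MT} L. McShine and P. Tetali. On the mixing time of the triangulation walk and other Catalan structures. In \emph{Randomization Methods in Algorithm Design}, DIMACS Ser. 43, Amer. Math. Soc., 1999.

\bibitem{MRS} M. Molloy, B. Reed and W. Steiger. On the mixing rate of the triangulation walk. In \emph{Randomization Methods in Algorithm Design}, DIMACS Ser. 43, Amer. Math. Soc., 1999.

\bibitem{Remy} J.-L. R\'emy. Un proc\'ed\'e it\'eratif de d\'enombrement d'arbres binaires et son application \`a leur g\'en\'eration al\'eatoire. \emph{RAIRO Inform. Th\'eor.} 19 (1985), 179--195.

\bibitem{Schw} J. Schweinsberg. An $O(n^2)$ bound for the relaxation time of a Markov chain on cladograms. \emph{Random Structures Algorithms} 20 (2002), 59--70.

\end{thebibliography}

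\end{document}
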